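\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\euc}{\mathrm{euc}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}

\title[Lipschitz metrics and the Gauss inequality]{Lipschitz Riemannian metrics are CAT($\kappa$) exactly when they satisfy the Gauss inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

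\begin{abstract}
We characterize, in every dimension $n\geq3$, the locally Lipschitz Riemannian metrics whose Alexandrov curvature is at most $\kappa$. They are the metrics in which every $C^2$ surface satisfies the Gauss inequality $K\leq\kappa+|H|^2/4$, with mean curvature measured by one-sided variations of area. Equivalently, the distributional sectional curvature is at most $\kappa$, and so is the curvature of every surface trapped in the null set along which the metric is creased.

We deduce a necessary and sufficient condition for a continuous, piecewise smooth metric to have curvature at most $\kappa$. It allows creases of all codimensions and extends Kosovskii's gluing theorem.

Finally, we determine the optimal Alexandrov curvature upper bound of an arbitrary quasihyperbolic domain in terms of its distance function. In particular, we characterize the quasihyperbolic domains that are CAT(0).
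\end{abstract}

\maketitle

\section{Introduction and main results}
\subsection{Background and main results}
A \emph{Lipschitz metric} on a domain $U\subset\R^n$ is a Riemannian metric $g$ with locally Lipschitz coefficients. We write $d_g$ for its length distance. Such metrics appear when smooth metrics are glued together or when a supremum of conformal metrics is taken. A prominent example is the quasihyperbolic metric $\delta^{-2}g_{\euc}$ of Gehring and Palka \cite{GP}, where $\delta$ is the distance to the complement of a domain $\Omega\subsetneq\R^n$. Ikonen and Pandey \cite{IP} recently proved that this metric is always $\CAT(2)$, and deduced V\"ais\"al\"a's conjectures on its geodesics. They point out that the known links between the curvature tensor and Alexandrov curvature stop short of this regularity \cite[Remark~5.2]{IP}. This leads to the following problem.

\medskip

\textit{Problem.} Find a differential inequality for a Lipschitz metric $g$ that holds if and only if $(U,d_g)$ is locally $\CAT(\kappa)$.

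\medskip

For smooth metrics, the answer is the bound $\sec_g\leq\kappa$ on the sectional curvature. In dimension two, it is given by Reshetnyak's theory \cite{Res93}: in isothermal coordinates $g=e^{2w}g_{\euc}$, the condition is $-\Delta w\leq\kappa e^{2w}$. In higher dimensions, $\sec_g\leq\kappa$ still makes sense in distributions. Er\"os, Kunzinger, Ohanyan and Vardabasso proved that it implies the local $\CAT(\kappa)$ property for $C^1$ metrics. For Lipschitz metrics, they obtain a local upper bound with an unspecified constant \cite[Theorem~3.7 and Proposition~3.11]{EKOV}. Sharp criteria are known for two special singularities: smooth boundaries, by Alexander, Berg and Bishop \cite{ABB}, and gluings along a smooth hypersurface, by Kosovskii \cite{Kos}. Lytchak and Stadler \cite{LS} gave a sufficient condition for conformal deformations.

Lower curvature bounds admit distributional characterizations; see \cite{MR} for Ricci curvature and \cite{OAI} for sectional curvature. Upper bounds cannot be read off from the distributional curvature tensor in this way. For instance, the quasihyperbolic metric of the twice punctured space has distributional sectional curvature at most $1$, while its optimal Alexandrov bound is $2$ \cite[Theorem~1.3 and Lemma~5.3]{IP}.

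We solve the problem by testing the metric on surfaces. A \emph{$C^2$ surface} is a $C^2$ immersion $u\colon D\to U$ of an open set $D\subset\R^2$. The metric $u^*g$ is Lipschitz, so it has an area measure $dA$ and a Gauss curvature form $\cK_u$, which is a distribution. When $\cK_u$ is a measure, $K_u\,dA$ denotes its absolutely continuous part. The mean curvature vector may be undefined, because $g$ need not be differentiable at any point of the surface. Instead, we call a nonnegative $m\in L^2_{\loc}(D)$ a \emph{mean curvature bound} for $u$ if
\begin{equation}\label{eq:mcb}
\liminf_{t\downarrow0}\frac{\Area(u+tV)-\Area(u)}{t}\geq-\int_D m\,|V|_g\,dA
\end{equation}
for every $V\in C^1_c(D;\R^n)$; the areas are taken over the support of $V$. For smooth $g$, the least such function is $|H|_g$, where $H$ is the trace of the second fundamental form. We say that $u$ is \emph{stationary on} a Borel set $E\subset D$ if some mean curvature bound vanishes on $E$. Lastly, the \emph{crease set} $\Sigma_g\subset U$ is the set of points that are not Lebesgue points of $\nabla g$. It has Lebesgue measure zero.

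Our main result is the following.

\begin{theorem}\label{thm:main}
Let $g$ be a Lipschitz metric on a domain $U\subset\R^n$, $n\geq3$, and let $\kappa\in\R$. The following are equivalent.
\begin{enumerate}
\item $(U,d_g)$ is locally $\CAT(\kappa)$.
\item Every $C^2$ surface $u$ and every mean curvature bound $m$ for $u$ satisfy, in distributions, the Gauss inequality
\[
\cK_u\leq\Bigl(\kappa+\frac{m^2}{4}\Bigr)\,dA .
\]
\item $\sec_g\leq\kappa$ in distributions, and $K_u\leq\kappa$ almost everywhere on $E$ whenever a $C^2$ surface $u$ is stationary on a Borel set $E\subset u^{-1}(\Sigma_g)$.
\end{enumerate}
\end{theorem}

The first half of (3) guarantees that $\cK_u$ is a measure, see Lemma~\ref{lem:apriori}. The second half identifies exactly what the curvature tensor misses. It is vacuous when the creases are too thin to carry surfaces.

\begin{corollary}\label{cor:thin}
Suppose that $\Sigma_g$ meets every $C^2$ surface in a set of zero area; this holds if $g$ is $C^1$ or if $\mathcal H^2(\Sigma_g)=0$. Then $(U,d_g)$ is locally $\CAT(\kappa)$ if and only if $\sec_g\leq\kappa$ in distributions.
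\end{corollary}

\begin{remark}
All the conditions are local and invariant under smooth changes of coordinates, so the results hold on manifolds. For complete metrics, the global $\CAT(\kappa)$ property follows from the local one in the usual way. One needs simple connectivity if $\kappa\leq0$, and uniqueness of geodesics shorter than $\pi/\sqrt\kappa$ if $\kappa>0$; see \cite{AKP}.
\end{remark}

For piecewise smooth metrics, Theorem~\ref{thm:main} reduces to pointwise inequalities between tensors. Let $U$ carry a locally finite smooth triangulation, and let $g$ be continuous on $U$ and smooth on each closed $n$-simplex. Let $V$ be a normal vector to an open simplex $\sigma$. Choose a closed $n$-simplex $\tau\supset\sigma$ whose tangent cone contains $V$, and set
\[
\beta_V=-g(\mathrm{II}^\tau,V),
\]
where $\mathrm{II}^\tau$ is the second fundamental form of $\sigma$ for the smooth metric $g|_\tau$. The form $\beta_V$ does not depend on $\tau$. It is positive if lengths in $\sigma$ grow when $\sigma$ is pushed in the direction $V$.

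\begin{theorem}\label{thm:gluing}
Such a metric $g$, with $n\geq 3$, is locally $\CAT(\kappa)$ if and only if the following hold.
\begin{enumerate}
\item[(a)] $\sec_g\leq\kappa$ in every $n$-simplex.
\item[(b)] $\beta_\nu+\beta_{-\nu}\geq0$ on every $(n-1)$-simplex with unit normals $\pm\nu$.
\item[(c)] If $\sigma$ is an open simplex with $2\leq\dim\sigma\leq n-1$, and $\Pi\subset T_x\sigma$ is a two-plane such that $\tr_\Pi\beta_V\geq0$ for all normal vectors $V$ at $x$, then the intrinsic curvature of $\sigma$ satisfies $\sec_\sigma(\Pi)\leq\kappa$.
\end{enumerate}
\end{theorem}

For a metric creased along one hypersurface, this is Kosovskii's theorem \cite{Kos}. The conditions in higher codimension do not follow from those in codimension one, see Section~\ref{sec:codim}.

We return to quasihyperbolic domains $(\Omega,k_\Omega)$. Let $Z(x)$ be the convex hull of the points of $\R^n\setminus\Omega$ nearest to $x$. The \emph{medial axis} consists of the points $x\in\Omega$ with more than one nearest point. For a $C^2$ surface $S\subset\Omega$, let $K_0$, $H_0$ and $\Delta_S$ be its Euclidean Gauss curvature, mean curvature vector and Laplacian. We call $x\in S$ \emph{balanced} if
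\[
\delta(x)^2H_0(x)=2(z-x)^\perp\quad\text{for some }z\in Z(x),
\]
where $\perp$ denotes the component normal to $S$. Since $\delta$ is locally semiconcave, both $\delta$ and $\delta|_S$ are twice differentiable almost everywhere.

\begin{theorem}\label{thm:qh}
For a domain $\Omega\subsetneq\R^n$, $n\geq3$, the space $(\Omega,k_\Omega)$ is locally $\CAT(\kappa)$ if and only if the following hold.
\begin{enumerate}
\item[(i)] $\delta\tr_\Pi\Hess\delta-1\leq\kappa$ almost everywhere, for every two-plane $\Pi$.
\item[(ii)] For every $C^2$ surface $S\subset\Omega$, one has $\delta^2(K_0+\Delta_S\log\delta)\leq\kappa$ at $\mathcal H^2$-almost every balanced point of $S$ on the medial axis.
\end{enumerate}
In particular, $(\Omega,k_\Omega)$ is $\CAT(0)$ if and only if $\Omega$ is simply connected and \emph{(i)} and \emph{(ii)} hold with $\kappa=0$.
\end{theorem}

The local $\CAT(2)$ bound of \cite{IP} and their $\CAT(0)$ theorem for convex domains follow in a few lines, see Remark~\ref{rem:ip}. The criterion also gives bounds that neither the curvature tensor nor the smoothing used in \cite{IP} detects.

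\begin{theorem}\label{thm:skew}
Let $\Omega\subset\R^3$ be the complement of two perpendicular skew lines. The distributional sectional curvature of $(\Omega,k_\Omega)$ is nonpositive, and the least $\kappa$ for which $(\Omega,k_\Omega)$ is locally $\CAT(\kappa)$ is $3/4$.
\end{theorem}

\subsection{Outline of the manuscript}
Sections~\ref{sec:riem} and~\ref{sec:metric} contain the Riemannian and metric preliminaries. The main point there is that the curvature of a surface is local on Borel sets (Lemma~\ref{lem:local}).

In Section~\ref{sec:gauss}, we prove the Gauss inequality in $\CAT(\kappa)$ metrics. We compare a small disc of the surface with a cone obtained from Reshetnyak's majorization theorem. The comparison uses the convexity of energy along geodesic homotopies, as in Korevaar and Schoen \cite{KS}. The final passage to the logarithm of the conformal factor is a classical device, used by Beckenbach and Rad\'o \cite{BR}. Earlier Gauss inequalities in $\CAT(\kappa)$ spaces are due to Mese \cite{Mese} for minimal surfaces, and to Alexander and Bishop \cite{AB} under a bound on the full extrinsic curvature.

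In Section~\ref{sec:proof}, we complete the proof of Theorem~\ref{thm:main}. Following the strategy of Lytchak and Wenger \cite{LW}, we detect the ambient curvature on minimal discs, and we conclude with their isoperimetric characterization of $\CAT(\kappa)$ spaces. Minimal discs may lie in the crease set and need not be $C^2$. We reach them from $C^2$ surfaces by Lusin approximation and Lemma~\ref{lem:local}.

Theorems~\ref{thm:gluing} and~\ref{thm:qh} are derived in Section~\ref{sec:consequences}. Section~\ref{sec:examples} contains the proof of Theorem~\ref{thm:skew} and the example in codimension two.

\section{Preliminaries on Riemannian geometry}\label{sec:riem}

Constants $C$ and error terms are locally uniform and do not depend on the small parameters $\eps$, $r$, $t$. Norms without a subscript are Euclidean.

\subsection{Distributional curvature and mollification}
Let $\Gamma$ denote the Christoffel symbols of $g$. For constant vector fields $X,Y$, define the distribution $R_g(X,Y)=Lg(X,Y)+Q_g(X,Y)$ by
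\begin{align*}
Lg(X,Y)&=\partial_X\partial_Y\,g(X,Y)-\tfrac12\partial_X^2\,g(Y,Y)-\tfrac12\partial_Y^2\,g(X,X),\\
Q_g(X,Y)&=|\Gamma(X,Y)|_g^2-g(\Gamma(X,X),\Gamma(Y,Y)).
\end{align*}
For smooth $g$, it equals $\sec_g(X\wedge Y)|X\wedge Y|_g^2$. We say that $\sec_g\leq\kappa$ \emph{in distributions} if $R_g(X,Y)\leq\kappa|X\wedge Y|_g^2$ for all $X,Y$.

If every $R_g(X,Y)$ is locally bounded from above, then all components of the curvature tensor are Radon measures, by polarization. Smooth approximation shows that they transform tensorially under smooth changes of coordinates. Inequalities for constant fields then extend to continuous fields, so our definition agrees with that of \cite{EKOV}.

Let $\rho_\eps$ be a standard mollifier and $g_\eps=g*\rho_\eps$. We use the following form of a standard estimate; compare \cite{EKOV}.

\begin{lemma}\label{lem:moll}
If $\sec_g\leq\kappa$ in distributions, then $\sec_{g_\eps}\leq\kappa+e_\eps$, where $0\leq e_\eps\leq C$ and $e_\eps(x)\to0$ for every $x\notin\Sigma_g$.
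\end{lemma}

\begin{proof}
The operator $L$ commutes with convolution, so
\[
R_{g_\eps}=R_g*\rho_\eps+Q_{g_\eps}-Q_g*\rho_\eps .
\]
Here $Q_g$ is a quadratic form in the bounded function $\nabla g$, with coefficients depending smoothly on $g$. We may therefore take
\[
e_\eps(x)=C\eps+C\fint_{B(x,\eps)}|\nabla g-\nabla g_\eps(x)|.\qedhere
\]
\end{proof}

Note also that if $x\notin\Sigma_g$, then $g$ is differentiable at $x$ by Morrey's inequality, and $\nabla g_\eps(x)\to\nabla g(x)$.

\subsection{Curvature and first variation of surfaces}
A \emph{Sobolev surface} is an immersion $u\colon D\to U$ that belongs to $W^{2,p}_{\loc}$ for all $p<\infty$. Then $u$ is $C^1$, $\nabla u$ is differentiable almost everywhere, and $h=u^*g\in W^{1,p}_{\loc}$. We define
\begin{equation}\label{eq:K}
\cK_u=(\det h)^{-1/2}(Lh+Q_h)(e_1,e_2)\,dy .
\end{equation}
Equivalently, $\cK_u$ is the exterior derivative of a connection form. That form is linear in $\nabla h$, with coefficients depending smoothly on $h$. Hence $\cK_u$ is continuous under locally uniform convergence of $h$ with bounded $W^{1,p}$ norms. By approximation, $\cK_u$ is invariant under reparametrizations of the same Sobolev class, and $\cK_u=-\Delta w\,dy$ if $h=e^{2w}|dy|^2$. For smooth $g$, the Gauss equation gives
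\begin{equation}\label{eq:smoothgauss}
\cK_u\leq\bigl(\sec_g(\partial_1u\wedge\partial_2u)+\tfrac14|H|_g^2\bigr)\,dA ,
\end{equation}
and this extends to Sobolev surfaces by approximating $u$.

We define mean curvature bounds of Sobolev surfaces by \eqref{eq:mcb} as well. They are invariant under reparametrizations. They are also invariant under smooth changes of ambient coordinates, which alter a variation only by $O(t^2)$ in $C^1$.

Let $J(x,\xi)=(\det g_x(\xi_a,\xi_b))^{1/2}$ be the area integrand, and put $b_u=\operatorname{div}J_\xi(u,\nabla u)\in L^p_{\loc}$. Expanding in $\xi$ and integrating by parts, we see that the quotient in \eqref{eq:mcb} equals $\int q_t(V)\,dy+O(t)$, where
\[
q_t(V)=\frac{J(u+tV,\nabla u)-J(u,\nabla u)}{t}-b_u\cdot V .
\]
This expression contains no derivatives of $V$, and
\begin{equation}\label{eq:qlip}
|q_t(V)-q_t(W)|\leq(C+|b_u|)|V-W| .
\end{equation}
Consequently, $m$ is a mean curvature bound if and only if
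\begin{equation}\label{eq:qt}
\liminf_{t\downarrow0}\int q_t(V)\,dy\geq-\int m|V|_g\,dA
\end{equation}
for all \emph{bounded Borel} fields $V$ with compact support. Moreover, $u$ is stationary on $E$ if and only if the left-hand side is nonnegative for all such $V$ vanishing outside $E$. Indeed, outside $E$ one may take $m=C(1+|b_u|)$.

Suppose that $g$ has all one-sided directional derivatives at $u(y)$ for almost every $y\in E$. At such points, $q_t(V)\to\lambda_y(V)J(u,\nabla u)$ for a positively homogeneous Lipschitz function $\lambda_y$. By dominated convergence,
\begin{equation}\label{eq:lambda}
u\text{ is stationary on }E\iff\lambda_y\geq0\text{ for almost every }y\in E .
\end{equation}
If $E=D$, then $\max_{|V|_g\leq1}(-\lambda_y(V))$ is a mean curvature bound. At almost every $y$ such that $g$ is differentiable at $u(y)$, we have $\lambda_y=-g(H,\cdot)$, with $H$ given by the classical formula.

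\begin{lemma}\label{lem:apriori}
Let $\sec_g\leq\kappa$ in distributions, and let $u$ be a Sobolev surface. Then $\cK_u$ is a Radon measure with nonpositive singular part, and $K_u\leq\kappa+|H|_g^2/4$ almost everywhere on $u^{-1}(U\setminus\Sigma_g)$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:smoothgauss} and Lemma~\ref{lem:moll} to $u$ in the metric $g_\eps$. The mean curvature $H_\eps$ satisfies $|H_\eps|\leq C(1+|\nabla^2u|)$. The metrics $u^*g_\eps$ converge locally uniformly to $u^*g$ with bounded $W^{1,p}$ norms. Thus Fatou's lemma gives
\[
\cK_u\leq\Bigl(\kappa+\limsup_{\eps\to0}\bigl(e_\eps\circ u+\tfrac14|H_\eps|_{g_\eps}^2\bigr)\Bigr)\,dA
\]
along any sequence $\eps\to0$, and the right-hand side is locally integrable. Where $u\notin\Sigma_g$, we have $e_\eps\circ u\to0$ and $H_\eps\to H$ almost everywhere.
\end{proof}

\begin{lemma}[Locality]\label{lem:local}
Let $\sec_g\leq\kappa$ in distributions, and let $u,v\colon D\to U$ be Sobolev surfaces that agree on a Borel set $E$. Then $K_u=K_v$ almost everywhere on $E$, and $u$ is stationary on $E$ if and only if $v$ is.
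\end{lemma}

\begin{proof}
Sobolev functions that agree on a set have the same derivatives almost everywhere on it. Hence, almost everywhere on $E$, the two surfaces have the same first and second derivatives, and the same $h$, $\nabla h$, $Q_h$ and $b$. In particular, they have the same $q_t$ there, which proves the second claim.

Let $h_u$ and $h_v$ be the induced metrics. By Lemma~\ref{lem:apriori} and \eqref{eq:K}, both $Lh_u$ and $Lh_v$ are measures. It remains to compare their densities. Put $\zeta=u-v$. For almost every $y_0\in E$, on the disc $B(y_0,r)$ we have
\[
\zeta=o(r^2),\qquad\nabla\zeta=o(r),\qquad\nabla v=\nabla v(y_0)+O(r).
\]
Set $\xi_b=g_{v(y_0)}(\zeta,\partial_bv(y_0))$. As $g$ is Lipschitz, it follows that
\[
(h_u-h_v)_{ab}=\partial_a\xi_b+\partial_b\xi_a+o(r^2)\quad\text{on }B(y_0,r).
\]
The operator $L$ annihilates $\partial_a\xi_b+\partial_b\xi_a$. Let $\psi_r$ be a standard mollifier supported in $B(y_0,r)$. Since $\|\nabla^2\psi_r\|_{L^1}=Cr^{-2}$, we get $\langle Lh_u-Lh_v,\psi_r\rangle\to0$. For almost every $y_0$, this limit is the difference of the two densities.
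\end{proof}

\section{Preliminaries on metric geometry}\label{sec:metric}

\subsection{Alexandrov geometry}
Let $\mathbb M^2_\kappa$ be the model plane of curvature $\kappa$ and $D_\kappa$ its diameter. We refer to \cite{AKP} for the basic theory of $\CAT(\kappa)$ spaces. Geodesics of a Lipschitz metric are locally $C^{1,1}$ \cite{LY}; we only need that they have initial velocities.

\begin{theorem}[Majorization, \cite{Res68}]\label{thm:major}
Let $\gamma$ be a closed curve of length less than $2D_\kappa$ in a $\CAT(\kappa)$ space $X$. There are a convex, possibly degenerate, region $G\subset\mathbb M^2_\kappa$, a parametrization $c$ of its boundary with the same speed as $\gamma$, and a $1$-Lipschitz map $\Phi\colon G\to X$ with $\Phi\circ c=\gamma$.
\end{theorem}

The next inequality is well known; for $\kappa=0$, see \cite{KS}.

\begin{lemma}\label{lem:quad}
Let $(x_t)$ and $(x'_t)$, $t\in[0,1]$, be constant speed geodesics of lengths $\ell$ and $\ell'$ in a $\CAT(\kappa)$ space of sufficiently small diameter. Put $a=d(x_0,x'_0)$ and $b=d(x_1,x'_1)$. Then
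\[
d(x_t,x'_t)^2\leq(1-t)a^2+tb^2-t(1-t)(\ell-\ell')^2+Ct(\ell+a+b)^2(a^2+b^2).
\]
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:major}, applied to the quadrilateral $x_0x_1x_1'x_0'$, we may work in $\mathbb M^2_\kappa$. Move $x_0$ to $x_0'$ and $x_1$ to $x_1'$ along geodesics, with parameter $s\in[0,1]$. The connecting geodesics have lengths $\ell_s\leq\ell+a+b$. They carry Jacobi fields $Y_s$ with $|Y_s(0)|=a$ and $|Y_s(1)|=b$. In a parallel frame, the Jacobi equation gives
\[
Y_s(t)=(1-t)Y_s(0)+tY_s(1)+O\bigl(t\ell_s^2(a+b)\bigr),
\]
and the first variation formula gives $|Y_s(1)-Y_s(0)|\geq|d\ell_s/ds|$. Thus
\[
|Y_s(t)|^2\leq(1-t)a^2+tb^2-t(1-t)|d\ell_s/ds|^2+Ct\ell_s^2(a^2+b^2).
\]
Now integrate in $s$ and use the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Isoperimetric inequalities}
For $\ell<2D_\kappa$, let $a_\kappa(\ell)$ be the area of the round disc of perimeter $\ell$ in $\mathbb M^2_\kappa$, the smaller one if $\kappa>0$. It solves $\ell^2=4\pi a-\kappa a^2$.

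\begin{theorem}[{Lytchak--Wenger, \cite[Theorem~1.4]{LW}}]\label{thm:LW}
Let $X$ be a compact length space. Suppose that, for every $\eta>0$, every closed Lipschitz curve of length $\ell<2D_\kappa$ bounds a Lipschitz disc of parametrized Hausdorff area at most $a_\kappa(\ell)+\eta$. Then $X$ is $\CAT(\kappa)$.
\end{theorem}

\begin{theorem}[{Bol--Alexandrov, \cite[Section~2.2]{BZ}}]\label{thm:bol}
A smooth Riemannian disc with area $A$, boundary length $\ell$ and curvature $K$ satisfies
\[
\ell^2\geq\Bigl(4\pi-2\int(K-\kappa)^+\,dA\Bigr)A-\kappa A^2 .
\]
\end{theorem}

\section{The Gauss inequality in CAT($\kappa$) metrics}\label{sec:gauss}

This section is devoted to the implication $(1)\Rightarrow(2)$ of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:necessity}
Let $(U,d_g)$ be locally $\CAT(\kappa)$, and let $m$ be a mean curvature bound for a $C^2$ surface $u$. Then $\cK_u\leq(\kappa+m^2/4)\,dA$.
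\end{theorem}

The Lipschitz metric $u^*g$ has local isothermal coordinates of class $C^1$. They solve a divergence form equation with Lipschitz coefficients, so they belong to $W^{2,p}_{\loc}$ for all $p<\infty$. As the claim is local, we may assume that $u$ is a conformal Sobolev surface:
\[
u^*g=f\,|dy|^2,\qquad 0<f\in W^{1,p}_{\loc}.
\]
We may also assume that its image lies in a small closed ball $X\subset U$ that is convex and $\CAT(\kappa)$.

Below, $B=B(y_0,r)$, where $y_0$ ranges over a compact subset of $D$ and $r\to0$. The energy of a Lipschitz map $v\colon\overline B\to X$ is
\[
\mathcal E(v)=\frac12\int_B\bigl(|\partial_1v|_g^2+|\partial_2v|_g^2\bigr)\,dy .
\]
In particular, $\mathcal E(u)=\int_Bf\,dy$. The proof has two parts. First, the boundary values of $u$ have an efficient filling.

\begin{proposition}\label{prop:fill}
There is a $C$-Lipschitz map $v\colon\overline B\to X$ with $v=u$ on $\partial B$ and, uniformly in $y_0$,
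\[
\mathcal E(v)\leq\pi r^2\fint_{\partial B}f+\frac{\pi\kappa}{4}f(y_0)^2r^4+o(r^4).
\]
\end{proposition}

Second, the mean curvature controls how much energy a filling can save.

\begin{proposition}\label{prop:gain}
Every $C$-Lipschitz map $v\colon\overline B\to X$ with $v=u$ on $\partial B$ satisfies
\[
\mathcal E(u)\leq\mathcal E(v)+\frac{1+O(r^2)}{8}\int_B\bigl(r^2-|y-y_0|^2\bigr)m^2f^2\,dy .
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:necessity}]
Put $k=\kappa+m^2/4$. Combining the propositions and dividing by $\pi r^4$, we get
\[
\frac1{r^2}\Bigl(\fint_Bf-\fint_{\partial B}f\Bigr)\leq\frac\kappa4f(y_0)^2+\frac{1+O(r^2)}{8\pi r^4}\int_B\bigl(r^2-|y-y_0|^2\bigr)m^2f^2\,dy+o(1).
\]
Regard both sides as functions of $y_0$. In distributions, the left-hand side tends to $-\Delta f/8$ and the right-hand side to $(\kappa/4+m^2/16)f^2$. Hence
\begin{equation}\label{eq:lapf}
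-\Delta f\leq2kf^2 .
\end{equation}

The same inequality holds after any conformal change of parameter. Use a parameter whose complex derivative with respect to $y$ has modulus $e^{-a\cdot y/2}$, where $a\in\R^2$. In terms of $y$, inequality \eqref{eq:lapf} then reads $-\Delta(e^{a\cdot y}f)\leq2ke^{a\cdot y}f^2$. That is,
\[
-\Delta f-2a\cdot\nabla f-|a|^2f\leq2kf^2 .
\]
Thus $-\Delta f$ is a measure with nonpositive singular part. Almost everywhere, its density satisfies the last inequality for all rational $a$, and hence for $a=-\nabla f/f$. This gives $-\Delta f+|\nabla f|^2/f\leq2kf^2$ as measures. Therefore $\cK_u=-\frac12\Delta\log f\,dy\leq kf\,dy=k\,dA$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fill}]
Apply Theorem~\ref{thm:major} to $\gamma(\theta)=u(y_0+re^{i\theta})$. The barycenter of $c$ with respect to $d\theta$ lies in $G$. We use normal coordinates of $\mathbb M^2_\kappa$ centered at this point, so that $\int c\,d\theta=0$. Define
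\[
v(y_0+tre^{i\theta})=\Phi(t\,c(\theta)),\qquad0\leq t\leq1 .
\]
Since $|c|+|c'|\leq Cr$, this map is $C$-Lipschitz.

In normal coordinates, the model metric at $z$ is $|\xi|^2-\frac\kappa3|z\wedge\xi|^2+O(|z|^4|\xi|^2)$. Put $I=\int|c\wedge c'|^2\,d\theta$. As $\Phi$ is $1$-Lipschitz and $c$ has the same speed as $\gamma$,
\begin{align*}
\mathcal E(v)&\leq\frac14\int\bigl(|c|^2+|c'|^2\bigr)\,d\theta-\frac{\kappa}{24}I+O(r^6),\\
\pi r^2\fint_{\partial B}f&=\frac12\int|c'|^2\,d\theta-\frac\kappa6I+O(r^6).
\end{align*}
Wirtinger's inequality $\int|c|^2\leq\int|c'|^2$ now yields
\[
\mathcal E(v)\leq\pi r^2\fint_{\partial B}f+\frac\kappa8I+O(r^6).
\]

It remains to show that $I=2\pi f(y_0)^2r^4+o(r^4)$. Consider any sequence of discs with $r\to0$. After passing to a subsequence, the curves $c/(r\sqrt{f(y_0)})$ converge uniformly to a curve $\hat c$ with mean zero and $|\hat c'|\leq1$. The map $u$ is $C^1$ and conformal, and $\Phi$ is $1$-Lipschitz. Hence
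\[
|\hat c(\theta)-\hat c(\theta')|\geq|e^{i\theta}-e^{i\theta'}|.
\]
Squaring and integrating in both variables gives $\int|\hat c|^2\geq2\pi\geq\int|\hat c'|^2$. So equality holds in Wirtinger's inequality, and $|\hat c'|=1$. Therefore $\hat c$ is a unit circle centered at the origin. The derivatives converge weakly in $L^2$ and their norms converge, so they converge strongly. It follows that $I/(f(y_0)^2r^4)\to\int|\hat c\wedge\hat c'|^2=2\pi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gain}]
Let $t\mapsto u_t(y)$, $t\in[0,1]$, be the geodesic from $u(y)$ to $v(y)$. Let $V(y)$ be its initial velocity and $d(y)=|V(y)|_g$ its length. By Lemma~\ref{lem:quad}, the map $u_t$ is Lipschitz and
\begin{equation}\label{eq:convex}
\frac{\mathcal E(u_t)-\mathcal E(u)}{t}\leq\mathcal E(v)-\mathcal E(u)-\frac{1-t}{2}\int_B|\nabla d|^2+C\int_Bd^2 .
\end{equation}

We bound the left-hand side from below. The map $W=u_t-u$ vanishes on $\partial B$, and $W/t\to V$ pointwise and boundedly. The arithmetic-geometric mean inequality and the Lipschitz continuity of $g$ give, with summation over the two partial derivatives,
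\begin{gather*}
\tfrac12g_{u+W}(\nabla u,\nabla u)\geq J(u+W,\nabla u),\\
g_{u+W}(\nabla u,\nabla W)+\tfrac12g_{u+W}(\nabla W,\nabla W)\geq g_u(\nabla u,\nabla W)-C|W|^2 .
\end{gather*}
By conformality, $J(u,\nabla u)=f$ and $g_u(\nabla u,\nabla W)=J_\xi(u,\nabla u)\cdot\nabla W$. Adding the two inequalities and integrating by parts, we obtain
\[
\mathcal E(u_t)-\mathcal E(u)\geq t\int_Bq_t(W/t)\,dy-Ct^2 .
\]
By \eqref{eq:qlip} and \eqref{eq:qt}, the lower limit of the left-hand side of \eqref{eq:convex} as $t\downarrow0$ is at least $-\int_Bmfd\,dy$. Hence
\[
\mathcal E(u)-\mathcal E(v)\leq\int_B\bigl(mfd-\tfrac12|\nabla d|^2+Cd^2\bigr)\,dy .
\]

Let $\omega=(r^2-|y-y_0|^2)/4$. Since $-\Delta\omega=1$ and $d$ vanishes on $\partial B$, Picone's inequality gives $\int_B|\nabla d|^2\geq\int_Bd^2/\omega$. Also $\omega\leq r^2$, so
\[
\mathcal E(u)-\mathcal E(v)\leq\int_B\Bigl(mfd-\frac{1-2Cr^2}{2\omega}d^2\Bigr)dy\leq\frac{1}{2(1-2Cr^2)}\int_B\omega m^2f^2\,dy .
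\]
This is the claim.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

By Theorem~\ref{thm:necessity}, it remains to prove $(2)\Rightarrow(3)$ and $(3)\Rightarrow(1)$. Corollary~\ref{cor:thin} is then immediate.

\subsection{The distributional bound}
Assume (2). The second half of (3) follows by choosing a mean curvature bound that vanishes on $E$.

For the first half, fix independent vectors $X,Y$ and consider the planes $y\mapsto z+y_1X+y_2Y$. For almost every $z$, the metric $g$ is differentiable almost everywhere on this plane. Then $|H|_g\leq C|\nabla g|$ is a mean curvature bound. By (2) and \eqref{eq:K}, the induced metric $h$ satisfies
\[
Lh(e_1,e_2)\leq\kappa|X\wedge Y|_g^2+C|\nabla g|^2 .
\]
We integrate in $z$ and use $|Q_g|\leq C|\nabla g|^2$ to obtain
\begin{equation}\label{eq:rough}
R_g(X,Y)\leq\kappa|X\wedge Y|^2_g+C|\nabla g|^2 .
\end{equation}
Thus the curvature tensor is a measure, and $R_g(X,Y)$ has nonpositive singular part.

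Let $x\notin\Sigma_g$ be a Lebesgue point of the curvature tensor. Choose a quadratic change of coordinates, with identity differential at $x$, after which $\nabla g(x)=0$. Condition (2) is invariant, so \eqref{eq:rough} holds in the new coordinates. Averaging it over small balls around $x$ shows that the density of $R_g(X,Y)$ at $x$ is at most $\kappa|X\wedge Y|_g^2$. Hence $\sec_g\leq\kappa$ in distributions.

\subsection{Stationary Sobolev surfaces}
In the rest of the section, we assume (3).

\begin{proposition}\label{prop:stat}
If a Sobolev surface $u\colon D\to U$ is stationary on $D$, then $K_u\leq\kappa$ almost everywhere.
\end{proposition}

\begin{proof}
On $u^{-1}(U\setminus\Sigma_g)$, we have $H=0$ almost everywhere by \eqref{eq:lambda}. There the claim follows from Lemma~\ref{lem:apriori}.

By the Lusin property of Sobolev functions \cite[Section~3.10]{Zie}, almost all of $u^{-1}(\Sigma_g)$ is covered by countably many Borel subsets $E_j$ on which $u$ and $\nabla u$ agree with $v_j$ and $\nabla v_j$ for some $C^2$ map $v_j$. On a neighbourhood of $E_j$, the map $v_j$ is a $C^2$ surface in $U$. By Lemma~\ref{lem:local}, it is stationary on $E_j$. Condition (3) and Lemma~\ref{lem:local} give $K_u=K_{v_j}\leq\kappa$ almost everywhere on $E_j$.
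\end{proof}

\subsection{Minimal discs}
Fix a point of $U$, which we take to be the origin. For small $r$, let $X$ be the closed Euclidean ball $\overline B(0,r)$ with the length metric induced by $g$. We prove that $X$ is $\CAT(\kappa)$. This gives (1), because the distance of $X$ agrees with $d_g$ near the origin and small balls in $X$ are convex.

Using a cutoff function, modify $g$ outside $B(0,2r)$ so that it equals $g_0=g(0)$ outside $B(0,3r)$. The Lipschitz constant of the modified metric is bounded independently of $r$. Let $g_\eps$, $\eps<r$, now denote its mollifications on $\R^n$. Their Christoffel symbols are uniformly bounded and vanish outside $B(0,4r)$. Hence, for small $r$,
\begin{equation}\label{eq:hess}
\Hess_{g_\eps}|x-z|^2\geq g_{\euc}\quad\text{on $\R^n$, for every }z\in X .
\end{equation}
Moreover, $\sec_{g_\eps}\leq C$ on $X$ by Lemma~\ref{lem:moll}.

\begin{proposition}\label{prop:plateau}
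If $r$ is small enough, the following holds for every smooth regular Jordan curve $\gamma$ in $B(0,r)$ of $g$-length $\ell<2D_\kappa$ and every $\eta>0$. Some weakly monotone reparametrization of $\gamma$ bounds a Lipschitz disc in $X$ of area at most $a_\kappa(\ell)+\eta$.
\end{proposition}

\begin{proof}
Let $\mathbb D$ be the unit disc. By Morrey's theorem \cite{Mor}, there is a weakly conformal $g_\eps$-harmonic map $u_\eps\colon\mathbb D\to\R^n$ of least $g_\eps$-area among the maps in $W^{1,2}\cap C(\overline{\mathbb D})$ that parametrize $\gamma$ weakly monotonically on $\partial\mathbb D$. It is $C^1$ up to the boundary \cite{HH}. We normalize it by a three-point condition. By \eqref{eq:hess}, the functions $|u_\eps-z|^2$, $z\in X$, are subharmonic. In particular, $u_\eps$ takes values in $X$. Comparison with a cone shows that its area, which equals its energy, is at most $Cr\ell$. If $\kappa>0$, we take $r$ so small that $2CrD_\kappa\leq2\pi/\kappa$.

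\emph{Step 1: the limit disc.} The Courant--Lebesgue lemma and the maximum principle for $|u_\eps-z|^2$ show that the maps $u_\eps$ are equicontinuous on $\overline{\mathbb D}$. Write $u_\eps^*g_\eps=e^{2w_\eps}|dy|^2$. The Gauss equation gives $\Delta w_\eps\geq-Ce^{2w_\eps}$ away from the isolated branch points, where $w_\eps=-\infty$. By \eqref{eq:hess}, we have $\Delta|u_\eps|^2\geq|\nabla u_\eps|^2$. So there is a constant $M$, independent of $\eps$, such that
\begin{equation}\label{eq:subh}
w_\eps+M|u_\eps|^2\quad\text{is subharmonic in }\mathbb D .
\end{equation}
Then $\exp(2w_\eps+2M|u_\eps|^2)$ is subharmonic with bounded integral, and so $\nabla u_\eps$ is locally bounded, uniformly in $\eps$. Since $|\Delta u_\eps|\leq C|\nabla u_\eps|^2$, the maps are bounded in $W^{2,p}_{\loc}$ for all $p<\infty$.

A subsequence converges, uniformly on $\overline{\mathbb D}$ and in $C^1_{\loc}(\mathbb D)$, to a map $u\in W^{1,2}\cap W^{2,p}_{\loc}$ that parametrizes $\gamma$ weakly monotonically on $\partial\mathbb D$. We have $u^*g=e^{2w}|dy|^2$ with $e^w$ continuous. As $u$ is not constant, \eqref{eq:subh} implies that $w+M|u|^2$ is subharmonic and not identically $-\infty$. Hence the open set $D=\{w>-\infty\}$ has full measure, and $-\Delta w$ is a measure with nonpositive singular part.

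\emph{Step 2: its curvature.} Let $V\in C^1_c(D;\R^n)$, and let $t$ be small. The minimality of $u_\eps$ and the $C^1$ convergence give $\Area(u+tV)\geq\Area(u)$ over the support of $V$. Thus $u|_D$ is a Sobolev surface that is stationary on $D$. By Proposition~\ref{prop:stat} and Step~1,
\[
-\Delta w\leq\kappa e^{2w}\quad\text{as measures on }\mathbb D .
\]
For $s<1$, let $A(s)$ and $\ell(s)$ be the area and the boundary length of $u|_{B(0,s)}$. Let $w^\sigma=w*\rho_\sigma$. Then $e^{w^\sigma}\to e^w$ locally uniformly, and
\[
\bigl(-\Delta w^\sigma-\kappa e^{2w^\sigma}\bigr)^+\leq|\kappa|\,\bigl|e^{2w}*\rho_\sigma-e^{2w^\sigma}\bigr|\to0
\]
locally uniformly. Theorem~\ref{thm:bol}, applied to $e^{2w^\sigma}|dy|^2$, gives in the limit
\begin{equation}\label{eq:iso}
\ell(s)^2\geq4\pi A(s)-\kappa A(s)^2 .
\end{equation}

\emph{Step 3: its boundary length.} Let $P_\eps$ and $P$ be the harmonic extensions of the boundary values of $M|u_\eps|^2$ and $M|u|^2$. By \eqref{eq:subh}, the function $\exp(w_\eps+M|u_\eps|^2-P_\eps)$ is subharmonic. It is continuous on $\overline{\mathbb D}$, and its integral over $\partial\mathbb D$ is the $g_\eps$-length of $\gamma$. Letting $\eps\to0$, we find that
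\[
\int_0^{2\pi}\exp\bigl(w+M|u|^2-P\bigr)(se^{i\theta})\,d\theta\leq\ell\quad\text{for }s<1 .
\]
The function $M|u|^2-P$ is continuous on $\overline{\mathbb D}$ and vanishes on the boundary. Therefore $\limsup_{s\to1}\ell(s)\leq\ell$.

By \eqref{eq:iso}, the area $A$ of $u$ satisfies $4\pi A-\kappa A^2\leq\ell^2$. If $\kappa>0$, then also $A\leq2\pi/\kappa$. In all cases, we conclude that $A\leq a_\kappa(\ell)$. Finally, $u$ is a competitor for $u_\eps$, and $g_\eps\to g$ uniformly on $X$. So the $g$-area of the Lipschitz disc $u_\eps$ is at most $A+o(1)$.
\end{proof}

Now let $\gamma$ be any closed Lipschitz curve in $X$ of length less than $2D_\kappa$. Since $n\geq3$, it is a limit, uniformly and in $W^{1,1}$, of smooth regular Jordan curves $\gamma_j$ in $B(0,r)$. The lengths converge, and the areas of the straight line homotopies from $\gamma$ to $\gamma_j$ tend to zero. The reparametrization of $\gamma_j$ in Proposition~\ref{prop:plateau} is joined to $\gamma_j$ by a Lipschitz annulus of zero area. Also, Hausdorff area in $X$ is Riemannian area, as $g$ is continuous. Thus the hypothesis of Theorem~\ref{thm:LW} holds, and $X$ is $\CAT(\kappa)$. This completes the proof of Theorem~\ref{thm:main}.\qed

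\section{Consequences of Theorem~\ref{thm:main}}\label{sec:consequences}

\subsection{Piecewise smooth metrics}

\begin{proof}[Proof of Theorem~\ref{thm:gluing}]
The metric is Lipschitz, and $\Sigma_g$ lies in the $(n-1)$-skeleton. The one-sided derivative $g'(x;V)$ exists everywhere. It equals $\partial_V(g|_\tau)(x)$ for any closed $n$-simplex $\tau$ whose tangent cone at $x$ contains $V$. In coordinates in which $\sigma$ is an open subset of a linear subspace,
\[
\beta_V(X,X)=\tfrac12g'(x;V)(X,X)-\partial_Xg(X,V).
\]
Hence $\beta_V$ is independent of $\tau$. It is also continuous in $(x,V)$ along $\sigma$, because there are locally finitely many simplices $\tau$ and their tangent cones form closed sets.

We first compute the distributional curvature. The derivative $\nabla g$ is piecewise smooth. Across an $(n-1)$-simplex $\sigma$ with Euclidean unit normal $N$, it jumps by $N\otimes T$ for a symmetric form $T$. The restriction of $T$ to $T_x\sigma$ is a positive multiple of $\beta_\nu+\beta_{-\nu}$. By the formula for $L$, the singular part of $R_g(X,Y)$ on $\sigma$ is
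\[
-\tfrac12T(W,W)\,\mathcal H^{n-1},\qquad W=\langle N,X\rangle Y-\langle N,Y\rangle X\in T_x\sigma,
\]
and faces of lower dimension carry no mass. So (a) and (b) together are equivalent to $\sec_g\leq\kappa$ in distributions. By Theorem~\ref{thm:main}, we may assume that they hold.

Let $v$ be a $C^2$ surface contained in an open simplex $\sigma$. Denote its tangent plane by $\Pi$ and its mean curvature vector within $\sigma$ by $H^\sigma$. A vector $V$ and its component $V^\perp$ normal to $\sigma$ lie in the same tangent cones. Computing with the corresponding smooth metric $g|_\tau$, we get
\begin{equation}\label{eq:stratum}
\lambda_y(V)=-g(H^\sigma,V)+\tr_\Pi\beta_{V^\perp}.
\end{equation}

Suppose that $g$ is locally $\CAT(\kappa)$, and let $\Pi\subset T_x\sigma$ be as in (c). Let $v$ be the exponential map of $\sigma$, restricted to a neighbourhood of $0$ in $\Pi$. By \eqref{eq:stratum}, the surface $v$ has a continuous mean curvature bound that vanishes at $0$. The Gauss inequality gives $\sec_\sigma(\Pi)=K_v(0)\leq\kappa$.

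Conversely, assume (c). Let a $C^2$ surface $u$ be stationary on a Borel set $E\subset u^{-1}(\sigma)$, where $\dim\sigma<n$. Locally, let $v$ be the composition of $u$ with a smooth retraction onto $\sigma$. Then $v=u$ on $E$, and $\nabla v=\nabla u$ almost everywhere on $E$. So either $E$ is a null set, or $\dim\sigma\geq2$ and $v$ is a $C^2$ surface near almost every point of $E$. In the latter case, Lemma~\ref{lem:local}, \eqref{eq:lambda} and \eqref{eq:stratum} show that, almost everywhere on $E$, we have $H^\sigma=0$ and $\tr_\Pi\beta_V\geq0$ for all normal vectors $V$. By Lemma~\ref{lem:local} and the Gauss equation in $\sigma$,
\[
K_u=K_v\leq\sec_\sigma(\Pi)\leq\kappa
\]
almost everywhere on $E$. Thus condition (3) of Theorem~\ref{thm:main} holds.
\end{proof}

\subsection{Quasihyperbolic domains}

\begin{proof}[Proof of Theorem~\ref{thm:qh}]
Write $g=e^{2F}g_{\euc}$ with $F=-\log\delta$. For Euclidean orthonormal vectors $X,Y$ spanning $\Pi$, we have
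\[
R_g(X,Y)=\delta^{-4}\bigl(\delta\tr_\Pi\Hess\delta-1\bigr)
\]
as measures \cite[Lemma~5.3]{IP}. The function $\delta^2-|x|^2$ is concave, so the singular part is nonpositive. Hence (i) is equivalent to $\sec_g\leq\kappa$ in distributions. The gradient of $\delta$ is continuous, relative to the set where it exists, at each point with a unique nearest point. So $\Sigma_g$ lies in the medial axis.

As $\delta^2$ is a minimum of squared distances to points, $F$ has the one-sided derivatives
\[
F'(x;V)=\max_{z\in Z(x)}\frac{\langle z-x,V\rangle}{\delta(x)^2}.
\]
Let $S$ be a $C^2$ surface. At almost every $x\in S$, the function $F|_S$ is differentiable. Then all the vectors $(z-x)/\delta^2$, $z\in Z(x)$, have the tangential component $\nabla_SF$. At such points,
\[
\lambda(V)=2F'(x;V)-\langle2\nabla_SF+H_0,V\rangle=\max_{z\in Z(x)}\Bigl\langle\frac{2(z-x)^\perp}{\delta^2}-H_0,V\Bigr\rangle .
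\]
Since $Z(x)$ is compact and convex, $\lambda\geq0$ if and only if $x$ is balanced. By \eqref{eq:lambda}, the surface is stationary on a set if and only if almost all points of the set are balanced.

Finally, the formula for a conformal change gives $K=\delta^2(K_0+\Delta_S\log\delta)$ almost everywhere on $S$. Therefore (i) and (ii) imply condition (3) of Theorem~\ref{thm:main}, and they follow from conditions (2) and (3). The last claim is the Cartan--Hadamard theorem, as $k_\Omega$ is complete.
\end{proof}

\begin{remark}\label{rem:ip}
We recover the local curvature bounds of \cite{IP}. Let $x\in S$ be balanced with respect to $z\in Z(x)$, and suppose that $\delta|_S$ is twice differentiable at $x$. Put $p=\delta H_0/2$. Then $\delta^2K_0\leq|p|^2$ and $\langle H_0,x-z\rangle=-2|p|^2$. The function $\delta^2-|\cdot-z|^2$ has a maximum at $x$, so $\Delta_S(\delta^2/2)\leq2-2|p|^2$. Hence
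\[
K=\delta^2K_0+\Delta_S(\delta^2/2)-2|\nabla_S\delta|^2\leq2-|p|^2\leq2 .
\]
Condition (i) holds with $\kappa=1$, since $\delta\Hess\delta\leq g_{\euc}$. So every quasihyperbolic domain is locally $\CAT(2)$.

If $\Omega$ is convex, then $\delta$ is concave and $(x-z)/\delta$ is a supergradient at $x$. Thus $\delta\Delta_S\delta\leq-2|p|^2$ and $K\leq-|p|^2\leq0$. Condition (i) holds with $\kappa=-1$. So $(\Omega,k_\Omega)$ is $\CAT(0)$.
\end{remark}

\section{Examples}\label{sec:examples}

\subsection{Two skew lines}
We prove Theorem~\ref{thm:skew}. After a similarity, the lines are $\R\times\{(0,1)\}$ and $\{0\}\times\R\times\{-1\}$. The medial axis is the saddle $S=\{4x_3=x_2^2-x_1^2\}$. Away from $S$, the metric is locally isometric to $\mathbb H^2\times\mathbb S^1$. So condition (i) of Theorem~\ref{thm:qh} holds with $\kappa=0$, and the distributional curvature is nonpositive.

Parametrize $S$ by $(s+t,s-t,-st)$, and put $N=2+s^2+t^2$. The Euclidean metric of $S$ is $(2+t^2)\,ds^2+2st\,ds\,dt+(2+s^2)\,dt^2$. It has determinant $2N$ and curvature $K_0=-N^{-2}$. On $S$, we have $\delta^2=(1+s^2)(1+t^2)$ and
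\[
\Delta_S\log\delta=\frac1{2\sqrt N}\operatorname{div}\Bigl(\frac{\sqrt N}{\delta^2}(s,t)\Bigr)=\frac1{\delta^2}\Bigl(\frac N{\delta^2}-\frac12-\frac1N\Bigr).
\]
Since $\delta^2\geq N-1$ and $N\geq2$, the quasihyperbolic curvature of $S$ satisfies
\[
K=\frac N{\delta^2}-\frac12-\frac1N-\frac{\delta^2}{N^2}\leq\frac12+\Bigl(\frac1{N-1}-\frac2N\Bigr)+\frac1{N^2}\leq\frac34 ,
\]
with equality at the origin. Any $C^2$ surface has the same curvature as $S$ almost everywhere on its intersection with $S$. To see this, apply Lemma~\ref{lem:local} to the surface and its retraction onto $S$. So (ii) holds with $\kappa=3/4$.

At the origin, $H_0=0$ and $Z(0)$ is the normal segment $[-e_3,e_3]$. By continuity, all nearby points of $S$ are balanced. Hence (ii) fails for every $\kappa<3/4$, and the theorem follows.\qed

\medskip

For comparison, let $r_1,r_2$ be the distances to the two lines. The smoothing of \cite{IP} replaces $1/\delta$ by $(r_1^{-\beta}+r_2^{-\beta})^{1/\beta}$. At the origin, the horizontal plane then has sectional curvature $2^{-2/\beta}$, which tends to $1$ as $\beta\to\infty$. The curvature bounds of these smooth metrics therefore do not converge to the optimal bound $3/4$.

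\subsection{Curvature carried by a crease of codimension two}\label{sec:codim}
Write the points of $\R^4$ as $(y,z)\in\R^2\times\R^2$. Let $a_1,a_2,a_3\in\R^2$ be unit vectors with sum zero, and consider
\[
g=e^{2F}g_{\euc},\qquad F(y,z)=\max_i\langle a_i,z\rangle-\tfrac18|y|^2 .
\]
The metric is smooth on each cell of a decomposition of $\R^4$ into three wedges, three half-hyperplanes and the plane $\{z=0\}$. On each cell, the intrinsic curvature is given by
\[
e^{2F}\sec(\Pi)=-\tr_\Pi\Hess F-|\pi_{\Pi^\perp}\nabla F|^2,
\]
where $F$ is restricted to the cell and $\pi$ denotes orthogonal projection.

On a wedge or a half-hyperplane, the gradient of $F$ at the origin is $\mu e$, where $e$ is a unit vector in the $z$-plane and $\mu\geq1/2$. With $\theta=|\pi_\Pi e|^2$, the curvature at the origin is at most $(2-\theta)/4-(1-\theta)/4=1/4$. Moreover, condition (b) of Theorem~\ref{thm:gluing} holds because $F$ is semiconvex. So, near the origin, the conditions on the wedges and half-hyperplanes hold for any given $\kappa>1/4$.

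On the plane $\{z=0\}$, however, the curvature at the origin is $1/2$. Also, $\tr\beta_V=2\max_i\langle a_i,V\rangle\geq0$ for every normal vector $V$. By Theorem~\ref{thm:gluing}, no neighbourhood of the origin is $\CAT(\kappa)$ for $\kappa<1/2$.

\end{document}
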